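\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}
\usepackage[letterpaper,margin=3cm]{geometry}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{theorem}[lemma]{Theorem}
\theoremstyle{definition}
\newtheorem{problem}[lemma]{Problem}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\e}{\varepsilon}
\newcommand{\MM}{\mathfrak{MM}(n,\Lambda,D)}
\newcommand{\MMbar}{\overline{\mathfrak{MM}}(n,\Lambda,D)}
\newcommand{\cT}{\mathcal T}
\newcommand{\cK}{\mathcal K}
\newcommand{\cR}{\mathcal R}
\newcommand{\cP}{\mathcal P}
\newcommand{\cA}{\mathcal A}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\supp}{\operatorname{supp}}

\title{Logarithmic Stability of Gel'fand's Inverse Problem\\ for Collapsing Manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

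\begin{document}
\maketitle

\begin{abstract}
We study the recovery of a compact space from its heat kernel, or from finitely many eigenvalues and eigenfunctions, observed in a ball. In the measured Gromov-Hausdorff closure of the Riemannian manifolds with bounded sectional curvature and diameter, we show that an error $\e$ in the heat kernel changes the space by at most $C|\log\e|^{-c}$, and that $J$ exact eigenpairs determine it up to $CJ^{-c}$. The constants are uniform, the collapse may have any codimension, and the singular set and the measure are recovered too. Both rates are optimal up to the value of $c$. They improve the triple-logarithmic estimate known for orbifolds and the double-logarithmic estimate known for non-collapsed manifolds. The main tool is a unique continuation estimate for waves whose loss is polynomial in the distance to the boundary of the optimal domain.
\end{abstract}

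\section{Introduction}

Fix $n\ge2$ and $\Lambda,D>0$. Let $\MM$ consist of the connected closed smooth Riemannian manifolds $M$ with
\begin{equation}\label{class}
\dim M=n,\qquad |R(M)|\le\Lambda^2,\qquad \operatorname{diam}M\le D,
\end{equation}
each carrying its volume measure normalized to have mass one. Here $R(M)$ is the sectional curvature. We write $\MMbar$ for the closure of this class in the measured Gromov-Hausdorff topology. A space $(X,\mu)$ in the closure can have any dimension up to $n$ and can be singular. By Fukaya \cite{F87} it carries a weighted Laplacian $\Delta_X$. Let $0=\lambda_0<\lambda_1\le\cdots$ be the eigenvalues of $-\Delta_X$, let $\phi_j$ be real eigenfunctions orthonormal in $L^2(X,\mu)$, and let
$$H(x,y,t)=\sum_j e^{-\lambda_jt}\phi_j(x)\phi_j(y)$$
be the heat kernel. We are concerned with the quantitative form of Gel'fand's problem \cite{G54}.

\begin{problem}
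Suppose that the heat kernel of $(X,\mu)\in\MMbar$, or a finite number of the pairs $(\lambda_j,\phi_j)$, is known in a ball $B(p,r_0)$ up to a small error. How accurately is $(X,\mu)$ determined?
\end{problem}

For smooth manifolds, uniqueness follows from the boundary control method of Belishev and Kurylev \cite{BK} and Tataru's unique continuation theorem \cite{Ta}. For non-collapsed manifolds, continuity was proved in \cite{AKKLT}, and estimates of $\log$-$\log$ type in \cite{BKL3,BILL}. On the whole of $\MMbar$, Kurylev, Lassas, Lu and Yamaguchi \cite{KLLY} proved uniqueness, and stability with an unspecified modulus of continuity. Honda and Lu \cite{HL} have since obtained uniqueness for a class of RCD spaces, and continuity for non-collapsed manifolds with bounded Ricci curvature, again without a rate.

The only rate we know of in the presence of collapse is due to Lassas, Lu and Yamaguchi \cite[Theorem 1.2]{LLY}. They assume that $X$ is an orbifold of dimension $n-1$ with a lower volume bound, that three covariant derivatives of the curvature of the approximating manifolds are bounded, and that the observed ball consists of regular points. From $J$ exact eigenpairs they recover $X$, outside a neighborhood of its singular set, with error $C(\log\log\log J)^{-c}$. The constant depends on $X$ and on the size of the neighborhood. We remove all of these restrictions and obtain the optimal type of rate.

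We measure the error by the pointed Gromov-Hausdorff-Prokhorov distance $d_{GHP}(X,X')$. This is the infimum of the numbers $\eta$ for which the metrics of $(X,p,\mu)$ and $(X',p',\mu')$ extend to a metric on $X\sqcup X'$ in which the Hausdorff distance of $X$ and $X'$, the Prokhorov distance of $\mu$ and $\mu'$, and the distance of $p$ and $p'$ are all at most $\eta$. It dominates the Gromov-Hausdorff distance $d_{GH}$. An \emph{$\e$-sampling} is a family of pairs $(z_\alpha,z'_\alpha)\in X\times X'$ which contains $(p,p')$, and is such that every point of $B(p,r_0)$ is within distance $\e$ of some $z_\alpha$ and every point of $B(p',r_0)$ is within distance $\e$ of some $z'_\alpha$. Nothing is assumed about the distances between the sample points. Primes always refer to the second space.

\begin{theorem}\label{thm-heat}
There are $c=c(n)>0$ and $C=C(n,\Lambda,D,r_0)$ with the following property. Let $(X,\mu),(X',\mu')\in\MMbar$, $p\in X$, $p'\in X'$ and $\e\in(0,1)$. Suppose that for some $\e$-sampling
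\begin{equation}\label{heat-data}
|H(z_\alpha,z_\beta,t)-H'(z'_\alpha,z'_\beta,t)|\le\e\qquad\text{for all }\alpha,\beta\text{ and all }t\in[1,2].
\end{equation}
Then
$$d_{GHP}(X,X')\le C|\log\e|^{-c}.$$
\end{theorem}

\begin{theorem}\label{thm-spec}
Let $X,X',p,p'$ be as above, $J\ge1$ and $\e\in[0,1)$. Suppose that for some $\e$-sampling
\begin{equation}\label{spec-data}
|\lambda_j-\lambda_j'|\le\e,\qquad|\phi_j(z_\alpha)-\phi_j'(z'_\alpha)|\le\e\qquad\text{for all }\alpha\text{ and }0\le j\le J.
\end{equation}
Then, with $c=c(n)>0$ and $C=C(n,\Lambda,D,r_0)$,
$$d_{GHP}(X,X')\le C\big(J^{-c}+|\log\e|^{-c}\big),$$
where the last term is zero if $\e=0$. In particular, let $U\supset B(p,r_0)$ be given as a set with the marked point $p$. Then the data $\{\lambda_j,\phi_j|_U\}_{j=0}^J$ determine a finite metric-measure space $\widehat X$ with $d_{GHP}(X,\widehat X)\le CJ^{-c}$.
\end{theorem}

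In the notation of \cite{LLY}, where $J=\delta^{-1}$, the error is thus $C\delta^c$ and the excluded set $S_{\sigma,\delta}$ is empty. The logarithmic rate is new for non-collapsed manifolds as well. Neither rate can be improved except in the exponent. In the next statement $\Lambda=1$, $D=10$ and $r_0=1/10$. The surfaces in it belong to $\MMbar$ for every $n\ge2$, as one sees by multiplying them by shrinking flat tori.

\begin{theorem}\label{thm-sharp}
{\rm(1)} For every $J\ge1$ there are two flat tori which satisfy \eqref{spec-data} with $\e=0$ and have Gromov-Hausdorff distance at least $cJ^{-2}$.

{\rm(2)} For a sequence of $\e$ tending to $0$ there are pairs of smooth metrics on the two-torus, converging in $C^2$ to a flat metric and equal to it on $B(p,r_0)$, with the following properties. Their heat kernels differ by at most $\e$ on $B(p,r_0)\times B(p,r_0)\times[\e,\infty)$, and their Gromov-Hausdorff distance is at least $c|\log\e|^{-3}$.
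\end{theorem}

Exponential instability of this kind is familiar in other inverse problems, see \cite{Ma,KRS}. We do not determine the best exponents. We also leave open whether the term $|\log\e|^{-c}$ in Theorem \ref{thm-spec} is needed when $J$ is as large as a power of $1/\e$. The space $\widehat X$ is obtained by selecting a model that fits the data, and we make no claim about an efficient algorithm.

\smallskip
The proof works on the smooth manifolds in $\MM$ and passes to the limit only at the end, so it uses no structure theory of collapse. As in the boundary control method, the data give inner products of solutions. From these we build a unitary map $\cT:L^2(M')\to L^2(M)$ that almost preserves what is seen in the observed ball. Unique continuation shows that $\cT$ almost intertwines the heat flows (Section \ref{sec-compare}) and that its smoothed kernel concentrates on a thin relation between $M$ and $M'$. This relation almost preserves distance and measure (Section \ref{sec-recon}). No slicing into domains of influence is needed, which saves one of the logarithms of \cite{LLY}.

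A second logarithm is saved in the unique continuation. The logarithmic estimates of \cite{BKL1,LL} hold at a positive distance $h$ from the boundary of the optimal domain. The known bounds for their constants grow like $\exp(h^{-C})$, see \cite{BILL,LLY,FO}. We show that the loss is polynomial in $h$. For a bounded function $w(t,x)$ put
\begin{equation}\label{Gs}
G_sw(t,x)=(4\pi s)^{-1/2}\int_\R e^{-(t-t')^2/4s}\,w(t',x)\,dt',\qquad s>0.
\end{equation}

\begin{theorem}\label{thm-uc}
Let $M$ be a complete connected $n$-dimensional Riemannian manifold with $|R(M)|\le\Lambda^2$, and let $p\in M$, $\rho>0$ and $0<T\le D$. Let $w$ be a smooth real solution of $\partial_t^2w=\Delta w$ on $\R\times M$ with $|w|\le1$. Suppose that, for some $\e\in(0,1)$,
$$|w(t,x)|\le\e\qquad\text{whenever }\ d(x,p)<\rho\ \text{ and }\ |t|+d(x,p)<T.$$
There are $A=A(n)\ge13$ and $h_0=h_0(n,\Lambda,D,\rho)>0$ such that, if $0<h\le h_0$ and
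$$h^{-A}|\log\e|^{-1}\le s\le h^A,$$
then
\begin{equation}\label{uc}
|G_sw(t,x)|\le\exp(-h^3/s)\qquad\text{for }\ |t|+d(x,p)\le T-h.
\end{equation}
If in addition $w$ is $1$-Lipschitz, then $|w|\le C(n,\Lambda,D,\rho)|\log\e|^{-1/2A}$ on the whole double cone $\{|t|+d(x,p)\le T\}$.
\end{theorem}

Filippas and Oksanen \cite{FO} proved a $\log$-$\log$ estimate on the whole optimal domain and asked whether it is optimal. Theorem \ref{thm-uc} gives a single logarithm for bounded global solutions of the free equation. Potentials and source terms, which they allow, are not treated here.

Theorem \ref{thm-uc} is proved in Section \ref{sec-uc}. The Gaussian smoothing in time and its use together with an elliptic estimate go back to Robbiano \cite{Ro}. Iterating along hyperboloid-like hypersurfaces is also standard \cite{BILL,FO}. The new point is that a timelike hypersurface of slope $1+\nu$ can be advanced by a fixed multiple of $\nu$, at a cost independent of $\nu$. Hence $O(\log(1/h))$ steps suffice. We prove this by a maximum principle in the complex frequency variable, which takes the place of Tataru's Carleman estimate.

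\section{Preliminaries}

\subsection{Local covers and harmonic functions}\label{sec-cover}

In this subsection and the next, $M$ is complete, $|R(M)|\le1$, and constants depend only on $n$. For $x_1\in M$, the \emph{local cover} at $x_1$ is the ball $\widetilde B=\{|y|<1\}\subset T_{x_1}M$ with the metric pulled back by $\exp=\exp_{x_1}$. By the Rauch and Hessian comparison theorems, $\exp:\widetilde B\to M$ is a local isometry and the metric of $\widetilde B$ is $2$-bi-Lipschitz to the Euclidean one. Moreover, for $y\ne0$,
\begin{equation}\label{hess}
\big|\nabla|y|\big|=1,\qquad\big|\nabla^2|y|\big|\le2/|y|,\qquad d(x_1,\exp y)\le|y|.
\end{equation}
None of this involves the injectivity radius of $M$.

\begin{lemma}\label{lem-harm}
There is $\vartheta=\vartheta(n)\in(0,1)$ such that complex-valued harmonic functions $u$ on $\R\times M$ satisfy
\begin{align}
|\nabla u(z)|&\le C\eta^{-1}\sup_{B(z,\eta)}|u|,&&0<\eta\le1,\label{CY}\\
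\sup_{B(z,3\eta)}|u|&\le C\Big(\sup_{B(z,\eta)}|u|\Big)^{\vartheta}\Big(\sup_{B(z,8\eta)}|u|\Big)^{1-\vartheta},&&0<\eta\le1/16.\label{3ball}
\end{align}
\end{lemma}

\begin{proof}
The first bound is the gradient estimate of Cheng and Yau \cite{CY}. The second is the three-ball inequality, and we recall the frequency argument of \cite{GL}. Lift $u$ to the local cover of $\R\times M$ at $z$, and set
$$I(\varrho)=\varrho^{-n}\int_{|y|=\varrho}|u|^2,\qquad \mathcal N(\varrho)=\varrho\int_{|y|<\varrho}|\nabla u|^2\Big/\int_{|y|=\varrho}|u|^2.$$
The Hessian of $|y|^2/2$ differs from the metric by $O(|y|^2)$. Green's formula and Rellich's identity therefore give $(\log I)'=2\mathcal N/\varrho+O(\varrho)$ and $\mathcal N'\ge-C\varrho\,\mathcal N$. Hence
$$\log\frac{I(4\eta)}{I(\eta)}\le C\mathcal N(4\eta)+C\le C\log\frac{I(7\eta)}{I(4\eta)}+C.$$
Also $I(\varrho)\le CI(4\eta)$ for $\varrho\le4\eta$, so local boundedness for uniformly elliptic equations gives $|u|^2\le CI(4\eta)$ on $\{|y|\le3\eta\}$. This proves \eqref{3ball}.
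\end{proof}

\subsection{Gaussian smoothing in time}

By a \emph{wave} we mean a smooth real solution of $\partial_t^2w=\Delta w$ on $\R\times M$ with $|w|\le1$. Formula \eqref{Gs} makes sense for complex $t$. If $w$ is a wave, then $G_sw$ is entire in $t$, and $(\varsigma,x)\mapsto G_sw(t+i\varsigma,x)$ is harmonic on $\R\times M$. For real $t$, the function $G_sw$ is again a wave, and $G_sG_{s'}=G_{s+s'}$.

We always have $|G_sw(t+i\varsigma,x)|\le e^{\varsigma^2/4s}$. If $|w(t',x)|\le\e$ for $|t'-t|<\eta$, the Gaussian tail bound gives
\begin{equation}\label{tail}
|G_sw(t+i\varsigma,x)|\le e^{\varsigma^2/4s}\big(\e+e^{-\eta^2/4s}\big).
\end{equation}
Let $s\le1$, and apply \eqref{CY} with radius $\sqrt s$. We get $|\nabla_{t,x}G_sw|\le Cs^{-1/2}$ everywhere. If $\sqrt s\le\eta$ and $|w|\le\e$ on $(t-\eta,t+\eta)\times B(x,\eta)$, we get
\begin{equation}\label{tail-grad}
|G_sw(t,x)|+|\nabla_{t,x}G_sw(t,x)|\le Cs^{-1/2}\big(\e+e^{-\eta^2/4s}\big).
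\end{equation}

\subsection{Heat kernels and distance functions}

Now let $M\in\MM$, and let constants depend on $n,\Lambda,D$. Write $L=-\Delta$ and $k_t^x=H(x,\cdot,t)\in L^2(M,\mu)$, so that $e^{-tL}f(x)=\langle f,k_t^x\rangle$. The Bishop-Gromov inequality gives $\mu(B(x,\eta))\ge c\eta^n$ for $\eta\le1$.

\begin{lemma}\label{lem-heat}
For $0<t\le1/2$,
\begin{equation}\label{gauss}
c\,t^ne^{-d(x,y)^2/4t}\le H(x,y,t)\le Ct^{-n}e^{-d(x,y)^2/4t}.
\end{equation}
For all $t>0$, with $\bar t=\min\{t,1\}$,
\begin{equation}\label{k-bounds}
1\le\|k_t^x\|\le C\bar t^{-n/2},\qquad\|k_t^x-k_t^y\|\le C\bar t^{-n}d(x,y).
\end{equation}
\end{lemma}

\begin{proof}
The Harnack inequality of Li and Yau \cite{LY} states that a positive solution of the heat equation satisfies, for $1<a\le2$ and $0<t_1<t_2$,
$$u(x,t_1)\le u(y,t_2)\Big(\frac{t_2}{t_1}\Big)^n\exp\Big(\frac{a\,d(x,y)^2}{4(t_2-t_1)}+\frac{C(t_2-t_1)}{a-1}\Big).$$
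Since $H(x,x,t_1)\ge\phi_0^2=1$, the choice $a=1+t$, $t_1=t^2$, $t_2=t$ gives the lower bound in \eqref{gauss}.

Two applications with $a=2$ give $H(x,y,t)\le CH(x_1,y_1,t+2t^2)$ for $x_1\in B_1=B(x,t)$ and $y_1\in B_2=B(y,t)$. Average this over $B_1\times B_2$ and use the Davies-Gaffney bound \cite{Da},
$$\langle e^{-t'L}1_{B_1},1_{B_2}\rangle\le\mu(B_1)^{1/2}\mu(B_2)^{1/2}e^{-d(B_1,B_2)^2/4t'}.$$
Since $(d-2t)_+^2/(1+2t)\ge d^2-Ct$ for $d\le D$, the upper bound follows.

The first part of \eqref{k-bounds} holds because $\|k_t^x\|^2=H(x,x,2t)$ is nonincreasing in $t$. For $t\le1$, the Bakry-\'Emery gradient estimate \cite{BGL} gives
$$|\nabla e^{-tL}f|^2\le Ce^{-tL/2}|\nabla e^{-tL/2}f|^2\le Ct^{-n-1}\|f\|^2.$$
This is the second part by duality. For $t>1$ use the semigroup property.
\end{proof}

Suppose that $M_i\to X$ in $\MMbar$, with Gromov-Hausdorff approximations $\psi_i:X\to M_i$ realizing the measured convergence. Then
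\begin{equation}\label{heat-conv}
H_{M_i}(\psi_i(x),\psi_i(y),t)\to H_X(x,y,t)
\end{equation}
uniformly for $x,y\in X$ and $t$ in compact subsets of $(0,\infty)$; see \cite{KLLY} or \cite{AHT}. In particular \eqref{gauss} holds on $X$.

The next lemma is a variant of \cite[Lemma 5.1]{FILLN}.

\begin{lemma}\label{lem-top}
Let $0<h\le1$ and $\rho>0$. If $|d(x,q)-d(y,q)|\le h$ for all $q$ with $d(q,p)\le\rho$, then $d(x,y)\le C(\Lambda,D,\rho)\sqrt h$.
\end{lemma}

\begin{proof}
By scaling we may assume $\Lambda=1$. If $d(x,p)\le\rho$, take $q=x$. Otherwise let $q$ be the point at distance $\rho$ from $p$ on a minimizing geodesic from $p$ to $x$, and put $a=d(q,x)$. Toponogov's theorem gives
$$\cosh d(y,x)\,\sinh\rho\le\cosh d(y,q)\,\sinh(\rho+a)-\cosh d(y,p)\,\sinh a.$$
Here $|d(y,q)-a|\le h$ and $|d(y,p)-\rho-a|\le h$. So the right side is at most $\sinh\rho+Ch$, and $d(x,y)^2\le Ch$.
\end{proof}

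\section{Quantitative unique continuation}\label{sec-uc}

Until the last step of this section, $M$ is complete, $|R(M)|\le1$, and all constants depend only on $n$. With $\vartheta$ from Lemma \ref{lem-harm}, fix
$$m_0=(72/\vartheta)^{1/2},\qquad m_1=8m_0.$$

\subsection{A holomorphic family of operators}

Let $\widetilde B$ be the local cover at a point $x_1$. Take $t_*\in\R$, $0<\ell\le1/16$ and $0<\nu\le m_1$, and define
\begin{equation}\label{def-b}
\xi(y)=\tfrac14-|y|,\qquad b=t_*+(1+\nu)\xi-\frac{\nu\xi^2}{4\ell},\qquad q=|\nabla b|^2-1,\qquad\delta=\nu\ell.
\end{equation}
The hypersurface $\{t=b(y)\}$ is timelike, and it is almost characteristic when $\nu$ is small. On the annulus $\cA=\{|\xi|<\ell\}$ we have $db/d\xi\in[1+\nu/2,1+3\nu/2]$. Together with \eqref{hess}, this gives
\begin{equation}\label{b-bounds}
\nu\le q\le C\nu,\qquad|\nabla q|\le C\nu/\ell,\qquad|\nabla b|\le C,\qquad|\nabla^2b|\le C/\ell.
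\end{equation}
Norms and inner products in this subsection are those of $L^2(\cA)$, with the inner product linear in the first argument. For $\zeta\in\mathbb C$ set
$$P(\zeta)=e^{\zeta b}(\zeta^2-\Delta)e^{-\zeta b}=L+\zeta Z-\zeta^2q,\qquad L=-\Delta,\quad Z=2\nabla b\cdot\nabla+\Delta b.$$
The operator $Z$ is formally skew-adjoint. For $\beta\ge1/\delta$ let
$$Q=\{\zeta:\ \beta/2\le\re\zeta\le3\beta/2,\ |\im\zeta|\le3\beta\}.$$
The first lemma is the usual commutator computation behind Carleman estimates. What matters is the factor $\nu$ on the right side.

\begin{lemma}\label{lem-comm}
For $\zeta\in Q$ and $V\in C_c^\infty(\cA)$,
$$\|P(\zeta)^*V\|\le C\|P(\zeta)V\|+C(\beta^3\nu/\ell)^{1/2}\|V\|.$$
\end{lemma}

\begin{proof}
We have $\zeta^{-1}P=S+Z-iS_1$, with the symmetric operators
$$S=(\re\zeta)\big(|\zeta|^{-2}L-q\big),\qquad S_1=(\im\zeta)\big(|\zeta|^{-2}L+q\big).$$
Put $F=\zeta^{-1}PV$. From $\re\langle F,V\rangle=\langle SV,V\rangle$ we obtain
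\begin{equation}\label{grad-V}
\|\nabla V\|^2\le C\beta^2\nu\|V\|^2+C\beta\|F\|\|V\|.
\end{equation}
Next,
\begin{equation}\label{SV}
\|SV\|^2=\re\langle F-(\Delta b)V,SV\rangle-2\re\langle\nabla b\cdot\nabla V,SV\rangle+\re\langle iS_1V,SV\rangle.
\end{equation}
Integration by parts gives
\begin{align*}
2\re\langle\nabla b\cdot\nabla V,LV\rangle&=\int\Big(2\nabla^2b(\nabla V,\nabla\overline V)-(\Delta b)|\nabla V|^2\Big),\\
2\re\langle\nabla b\cdot\nabla V,qV\rangle&=-\int\operatorname{div}(q\nabla b)\,|V|^2,\\
|\re\langle iS_1V,SV\rangle|&\le2|\im\langle LV,qV\rangle|\le2\|\nabla q\|_\infty\|\nabla V\|\|V\|.
\end{align*}
Insert these and \eqref{b-bounds} in \eqref{SV}, and apply Young's inequality to the first term. The result is
$$\|SV\|^2\le C\Big(\|F\|^2+\frac{\|V\|^2}{\ell^2}+\frac{\|\nabla V\|^2}{\beta\ell}+\frac{\beta\nu}\ell\|V\|^2+\frac\nu\ell\|\nabla V\|\|V\|\Big).$$
The last term is bounded by a constant times the sum of the two before it, since $\nu\le m_1$. By \eqref{grad-V},
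$$(\beta\ell)^{-1}\|\nabla V\|^2\le C(\beta\nu/\ell)\|V\|^2+C\|F\|^2+C\ell^{-2}\|V\|^2.$$
Finally $\ell^{-2}\le\beta\nu/\ell$, because $\beta\delta\ge1$. Hence $\|SV\|\le C\|F\|+C(\beta\nu/\ell)^{1/2}\|V\|$. The lemma follows from $P^*V=\bar\zeta(2SV-F)$.
\end{proof}

\begin{lemma}\label{lem-max}
There is $c_0\in(0,1/100]$ with the following property. Let $U(\zeta,y)$ be smooth, entire in $\zeta$, and supported for all $\zeta$ in a fixed compact subset of $\cA$. Put $F(\zeta)=P(\zeta)U(\zeta)$. If $\re\zeta_0=\beta$ and $|\im\zeta_0|\le2\beta$, then
$$\|U(\zeta_0)\|\le e^{-c_0\beta\delta}\sup_Q\|U\|+C\sup_Q\|F\|.$$
\end{lemma}

\begin{proof}
We may assume $U(\zeta_0)\ne0$. Put $\lambda=32c_0\delta/\beta$, and let $\zeta_1$ maximize
$$\log\|U(\zeta)\|^2-\lambda|\zeta-\zeta_0|^2$$
on the disc $|\zeta-\zeta_0|\le\beta/4$. If $\zeta_1$ is on the boundary, then $\|U(\zeta_0)\|\le e^{-c_0\beta\delta}\|U(\zeta_1)\|$ and we are done.

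Suppose that $\zeta_1$ is an interior point, and evaluate everything there. Write $\partial_\zeta U=\alpha U+W$ with $W\perp U$. Then
$$\partial_\zeta\log\|U\|^2=\alpha,\qquad\partial_\zeta\partial_{\bar\zeta}\log\|U\|^2=\|W\|^2/\|U\|^2.$$
The first and second order conditions at a maximum give
$$|\alpha|\le\lambda\beta/4\le\delta,\qquad\|W\|\le\sqrt\lambda\,\|U\|.$$
Differentiate $F=PU$ in $\zeta$ and pair with $U$:
$$\langle(Z-2\zeta q)U,U\rangle=\langle\partial_\zeta F-\alpha F,U\rangle-\langle W,P^*U\rangle.$$
The real part of the left side is $-2\re\zeta\int q|U|^2\le-\beta\nu\|U\|^2$. By Lemma \ref{lem-comm},
$$\beta\nu\|U\|\le\|\partial_\zeta F\|+\big(\delta+C\sqrt\lambda\big)\|F\|+C(\lambda\beta^3\nu/\ell)^{1/2}\|U\|.$$
Since $\lambda\beta^3\nu/\ell=32c_0\beta^2\nu^2$, the last term is absorbed if $c_0$ is small. Cauchy's estimate gives $\|\partial_\zeta F\|\le4\beta^{-1}\sup_Q\|F\|$. Moreover $\beta^{-1}\le\delta$ and $\sqrt\lambda\le\delta$. Therefore
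$$\|U(\zeta_0)\|\le\|U(\zeta_1)\|\le C\frac{\delta}{\beta\nu}\sup_Q\|F\|\le C\ell\delta\sup_Q\|F\|,$$
and $\ell\delta\le C$.
\end{proof}

\subsection{Crossing an almost characteristic hypersurface}

We keep the notation \eqref{def-b}, and put $\sigma=t-b(y)$ and
$$\Sigma^+=\Big\{(t,y):\ |\xi|<2\ell,\ \ -2\delta<\sigma<\frac{\delta\xi^2}{8\ell^2}-\frac{c_0\delta}{16}\Big\}.$$
Waves on $M$ are lifted to $\widetilde B$ without change of notation. The points $(t_*,y)$ with $|y|=1/4$ have $\xi=\sigma=0$, so they lie outside $\Sigma^+$.

\begin{lemma}\label{lem-lens}
There are $K_1\ge1$ and $c_2>0$ such that the following holds for $0<s\le c_2\delta^4$. If a wave $w$ satisfies $|w|\le\exp(-K_1\delta^2/s)$ on $\Sigma^+$, then
$$|G_sw(t_*,y_*)|\le\exp(-c_2\delta^2/s)\qquad\text{for }|y_*|=1/4.$$
\end{lemma}

\begin{proof}
Taking $c_2$ small makes $s$ as small as we wish and gives $\delta^2/s\ge s^{-1/2}$. So constants and powers of $s^{-1}$ can be absorbed into factors of the form $e^{-c\delta^2/s}$.

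\emph{Step 1: localization.} Let
$$\Sigma=\Big\{|\xi|\le\ell,\ \ -\delta\le\sigma\le\frac{\delta\xi^2}{8\ell^2}-\frac{c_0\delta}8\Big\}.$$
The functions $\sigma$ and $\delta\xi^2/\ell^2$ are $C$-Lipschitz on $\{|\xi|<2\ell\}$, and $\delta\le m_1\ell$. Hence $\Sigma^+$ contains a $c\delta$-neighborhood of $\Sigma$. Put $s_1=s/K_1$ and $v=G_{s_1}w$. Then $|w|\le e^{-\delta^2/s_1}$ on $\Sigma^+$. By \eqref{tail-grad}, there is $c_1>0$ independent of $K_1$ such that
$$|v|+|\nabla_{t,y}v|\le Cs_1^{-1/2}e^{-a}\quad\text{on }\Sigma,\qquad a=c_1\delta^2/s_1.$$
The same bound without $e^{-a}$ holds everywhere. We now fix $K_1=1+c_0/c_1$.

Choose $\chi\in C_c^\infty(-1,1)$ with $0\le\chi\le1$ and $\chi=1$ on $[-1/2,1/2]$, and put
$$u=\chi(\xi/\ell)\,\chi(\sigma/\delta)\,v,\qquad f=(\partial_t^2-\Delta)u.$$
The gradient and Hessian of the cutoff are $O(\delta^{-2})=O(s^{-1/2})$. Hence $|f|\le Cs^{-1}$ everywhere, and $|f|\le Cs^{-1}e^{-a}$ on $\Sigma$. On $\supp f$ we have $|\xi|\ge\ell/2$ or $|\sigma|\ge\delta/2$. It follows that
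$$\supp f\cap\{\sigma\le\delta/64\}\subset\Sigma,\qquad\supp u\cap\{\sigma\le-c_0\delta/8\}\subset\Sigma.$$

\emph{Step 2: Laplace transform.} Define
$$U(\zeta,y)=\int_\R e^{-\zeta\sigma}u\,dt,\qquad F(\zeta,y)=\int_\R e^{-\zeta\sigma}f\,dt.$$
Then $F=P(\zeta)U$. Take $\beta=a/2\delta$, so that $\beta\delta\ge1$. For $\beta/2\le\re\zeta\le3\beta/2$ and $\sigma\ge-\delta$ we have $|e^{-\zeta\sigma}|\le e^{3a/4}$. Splitting the integrals at $\sigma=-c_0\delta/8$ and at $\sigma=\delta/64$, respectively, we find in this strip
\begin{equation}\label{UF}
\|U(\zeta)\|\le Cs^{-1}e^{c_0\beta\delta/4},\qquad\|F(\zeta)\|\le Cs^{-1}e^{-\beta\delta/128}.
\end{equation}
Since $3c_0/4\le1/128$, Lemma \ref{lem-max} yields
\begin{equation}\label{U-small}
\|U(\beta+i\omega)\|\le Cs^{-1}e^{-3c_0\beta\delta/4}\qquad\text{for }|\omega|\le2\beta.
\end{equation}

\emph{Step 3: inversion.} Let $s_2=c_0\delta/2\beta=(c_0/c_1)s_1$. Then $s_1+s_2=s$ and $s_2\beta^2=c_0\beta\delta/2$. The Gaussian integral gives
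$$G_{s_2}u(b(y),y)=\frac1{2\pi}\int_\R e^{s_2(\beta+i\omega)^2}U(\beta+i\omega,y)\,d\omega.$$
Use \eqref{U-small} for $|\omega|\le2\beta$ and \eqref{UF} for $|\omega|>2\beta$. The $L^2(\cA)$ norm of the left side is then at most
$$Cs^{-3/2}\big(e^{(1/2-3/4)c_0\beta\delta}+e^{(1/4-3/2)c_0\beta\delta}\big)\le e^{-c\delta^2/s}.$$
Where $|\xi|\le\ell/2$, we have $u=v$ for $|\sigma|\le\delta/2$. So there $G_{s_2}u(b(y),y)$ differs from
$$\varphi(y)=G_{s_2}v(b(y),y)=G_sw(b(y),y)$$
by at most $e^{-\delta^2/16s_2}$. Hence $\varphi$ has $L^2$ norm at most $e^{-c'\delta^2/s}$ on $\{|\xi|\le\ell/2\}$, for some $c'>0$. It is also $Cs^{-1/2}$-Lipschitz there. Averaging over the ball of radius $\eta=e^{-c'\delta^2/ns}\le\ell/4$ about $y_*$ gives
$$|\varphi(y_*)|\le Cs^{-1/2}\eta+C\eta^{-n/2}e^{-c'\delta^2/s}\le e^{-c_2\delta^2/s}.$$
Since $b(y_*)=t_*$, this is the claim.
\end{proof}

\subsection{Propagation to the double cone}

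Put $r(x)=T-d(x,p)$. On the open double cone $\{|t|<r(x)\}$ define
$$\Theta(t,x)=\cosh r(x)-\cosh t,\qquad\gamma(t,x)=\min\{1,r(x)-|t|\}.$$
The next proposition lowers the level of $\Theta$ by a fixed factor. The hyperbolic cosine is used so that the constants do not depend on $T$.

\begin{proposition}\label{prop-step}
There are $\kappa\in(0,1/8]$ and $K\ge1$ with the following property. Let $(t_*,x_*)$ be a point of the open double cone with $d(x_*,p)\ge1$, and let $r_*,\Theta_*,\gamma_*$ be the values of $r,\Theta,\gamma$ there. Let $0<s\le\kappa\gamma_*^4$. If a wave $w$ satisfies $|w|\le\exp(-K\gamma_*^2/s)$ on the set
$$E=\{(t,x):\ |t|<r(x),\ \ \Theta\ge(1+\kappa)\Theta_*,\ \ \gamma\ge\gamma_*/2\},$$
then $|G_sw(t_*,x_*)|\le\exp(-\kappa\gamma_*^2/s)$.
\end{proposition}

\begin{proof}
By time reflection we may assume $t_*\ge0$. Put $\bar r=\min\{r_*,1\}$. We shall use
$$\gamma_*\le\bar r\le\sinh r_*,\qquad\tanh r_*\ge3\bar r/4,\qquad\Theta_*\le\cosh r_*-1\le\bar r\sinh r_*.$$
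Fix a minimizing geodesic from $x_*$ to $p$.

\smallskip
\emph{Case 1: $\sinh r_*\ge m_1\sinh t_*$.} Here the level set of $\Theta$ is steep, and Robbiano's elliptic argument is enough. From $(r_*-t_*)\cosh r_*\ge\sinh r_*-\sinh t_*\ge\frac12\sinh r_*$ we get $\gamma_*\ge3\bar r/8$. Let $\eta=\bar r/8m_0^2$, and let $x_2$ be the point of the geodesic at distance $2\eta$ from $x_*$.

Consider $x\in B(x_2,\eta)$ and $|t-t_*|<m_0\eta=\bar r/m_1$. Then $r(x)\ge r_*+\eta$, and
$$\sinh(t_*+m_0\eta)\le2\sinh t_*+2m_0\eta\le\frac{\sinh r_*}{2m_0}.$$
Therefore
$$\Theta(t,x)\ge\Theta_*+\eta\sinh r_*-\frac\eta2\sinh r_*\ge\Big(1+\frac1{16m_0^2}\Big)\Theta_*.$$
Also $r(x)-|t|\ge\gamma_*-\bar r/8\ge\gamma_*/2$. So $(t,x)\in E$ if $\kappa$ is small.

Let $u(\varsigma,x)=G_sw(t_*+i\varsigma,x)$ and $z=(0,x_2)$. By \eqref{tail} and $m_0\eta\le\gamma_*$, we have $|u|\le2e^{(1-m_0^2)\eta^2/4s}$ on $B(z,\eta)$. On $B(z,8\eta)$ we have $|u|\le e^{16\eta^2/s}$. Since $\vartheta m_0^2=72$, inequality \eqref{3ball} gives
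$$|G_sw(t_*,x_*)|=|u(0,x_*)|\le Ce^{-\eta^2/s}.$$
As $\eta\ge\gamma_*/8m_0^2$ and $\gamma_*^2/s\ge1/\kappa$, the claim follows for small $\kappa$.

\smallskip
\emph{Case 2: $m:=\sinh r_*/\sinh t_*<m_1$.} Put $\nu=m-1\in(0,m_1)$. We write $\asymp$ for comparability up to constants depending on $n$. Since $\sinh t_*\ge\bar r/m_1$, we have $\min\{t_*,1\}\asymp\bar r$. Hence $\coth t\asymp1/\bar r$ on $[t_*,r_*]$, and
$$\nu\asymp\log m=\int_{t_*}^{r_*}\coth t\,dt\asymp\frac{r_*-t_*}{\bar r}.$$
In particular $r_*-t_*\le C$. Consequently
\begin{equation}\label{nu-gamma}
\nu\bar r\asymp r_*-t_*\asymp\gamma_*,\qquad\Theta_*\le(r_*-t_*)\sinh r_*\le C\gamma_*\sinh r_*.
\end{equation}
Let $\ell=c_3\bar r$, where the small constant $c_3$ will be fixed below. The other constants in this paragraph and the next are independent of $c_3$. We have $\delta=\nu\ell\asymp c_3\gamma_*$. Let $x_1$ be the point of the geodesic at distance $1/4$ from $x_*$. In the local cover at $x_1$ there is $y_*$ with $|y_*|=1/4$ and $\exp y_*=x_*$. The triangle inequality gives
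$$r(\exp y)\ge r_*+\xi(y).$$

We claim that $\Sigma^+$ projects into $E$. A point of $\Sigma^+$ has $|\xi|<2\ell$ and
\begin{equation}\label{def-e}
t=t_*+m\xi-\tau,\qquad\frac{\delta\xi^2}{8\ell^2}+\frac{c_0\delta}{16}<\tau<3\delta.
\end{equation}
For small $c_3$ we have $|m\xi|+\tau\le\frac12\min\{t_*,1\}$. At all times this close to $t_*$, the hyperbolic sine is at least $c\sinh r_*$ and the hyperbolic cosine is at most $C\cosh r_*$. Also, for small $c_3$,
\begin{equation}\label{gap}
(r_*+\xi)-(t_*+m\xi)\ge\gamma_*-2\delta\ge\gamma_*/2,
\end{equation}
which shows that $\gamma(t,\exp y)\ge\gamma_*/2$. The function $\varphi(\xi)=\cosh(r_*+\xi)-\cosh(t_*+m\xi)$ has $\varphi(0)=\Theta_*$ and $\varphi'(0)=0$. By \eqref{gap},
$$\varphi''(\xi)\ge-(m^2-1)\cosh(t_*+m\xi)\ge-C\nu\bar r^{-1}\sinh r_*.$$
Since $\nu/\bar r=c_3\delta/\ell^2$, we obtain
$$\Theta(t,\exp y)\ge\varphi(\xi)+c\tau\sinh r_*\ge\Theta_*+\Big(c\tau-Cc_3\frac{\delta\xi^2}{\ell^2}\Big)\sinh r_*.$$

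Now fix $c_3$ small. By \eqref{def-e}, the last bracket is at least $c\delta$. By \eqref{nu-gamma} it follows that $\Theta\ge(1+\kappa)\Theta_*$ for small $\kappa$, which proves the claim. Since $\delta\asymp\gamma_*$, Lemma \ref{lem-lens} completes the proof when $K$ is large and $\kappa$ is small.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-uc}]
Assume first that $\Lambda\le1$ and $\rho\ge1$. Let $h\le\min\{\kappa,e^{-D}/4\}$. Put $\theta_j=(1+\kappa)^{-j}\cosh T$ and
$$\Omega_j=\{(t,x):\ |t|<r(x),\ \ \Theta(t,x)\ge\theta_j\}.$$
Then $\Omega_0$ is empty. Let $N$ be the least integer with $\theta_N\le h^2/2$. The set $\Omega_N$ contains $\{|t|+d(x,p)\le T-h\}$, because $\Theta\ge\cosh h-1$ there. On $\Omega_N$ we have $\gamma\ge\min\{1,\theta_N/\sinh T\}\ge h^3$.

Set $K_2=1+4K/\kappa$ and $s_j=K_2^{j-N}s$. Since $N\le C\log(1/h)$, there is $A=A(n)\ge13$ with $K_2^N\le h^{-A}$. The assumptions on $s$ then give
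$$\e\le e^{-1/s_0},\qquad s_j\le s\le\kappa\gamma^4\ \text{ on }\Omega_N\quad(0\le j\le N).$$
We prove by induction on $j\le N$ that
\begin{equation}\label{induction}
|G_{s_j}w|\le\exp(-\kappa\gamma^2/s_j)\qquad\text{on }\Omega_j.
\end{equation}
The case $j=0$ is vacuous. Assume \eqref{induction} for some $j<N$, and let $(t_*,x_*)\in\Omega_{j+1}$.

If $d(x_*,p)<1$, then the hypothesis on $w$ and \eqref{tail} give
$$|G_{s_{j+1}}w(t_*,x_*)|\le\e+e^{-\gamma_*^2/4s_{j+1}}\le2e^{-\gamma_*^2/4s_{j+1}}\le e^{-\kappa\gamma_*^2/s_{j+1}}.$$
If $d(x_*,p)\ge1$, the set $E$ of Proposition \ref{prop-step} lies in $\Omega_j$. Put $s'=s_{j+1}-s_j=4Ks_j/\kappa$. On $E$ the wave $G_{s_j}w$ is bounded by $\exp(-\kappa\gamma_*^2/4s_j)=\exp(-K\gamma_*^2/s')$. The proposition, applied to this wave, gives
$$|G_{s_{j+1}}w(t_*,x_*)|\le e^{-\kappa\gamma_*^2/s'}\le e^{-\kappa\gamma_*^2/s_{j+1}}.$$
This proves \eqref{induction}. The case $j=N$ gives $|G_sw|\le\exp(-\kappa h^2/s)$ for $|t|+d(x,p)\le T-h$.

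In general, multiply lengths and times by $\lambda=\max\{1,\Lambda,1/\rho\}$. This replaces $(h,s)$ by $(\lambda h,\lambda^2s)$. Since $\lambda\ge1$, the conditions on $s$ remain true, and $h^2/s$ is unchanged. Thus \eqref{uc} holds with $h_0=\lambda^{-1}\min\{\kappa,e^{-\lambda D}/4\}$.

For the last assertion take $h=|\log\e|^{-1/2A}$ and $s=h^A$. We may assume $h\le h_0$. We may also assume $T>h$, since otherwise the cone is the observed set. Every point of the closed cone is within distance $h$ of the set in \eqref{uc}, and $|w-G_sw|\le C\sqrt s$. Hence $|w|\le Ch$ on the closed cone.
\end{proof}

\section{Comparison of the two heat flows}\label{sec-compare}

In this section and in the first part of the next, $M,M'\in\MM$ are smooth and satisfy \eqref{heat-data} for an $\e$-sampling. Constants depend on $n,\Lambda,D,r_0$, and $\e$ is small in terms of these quantities. With $A=A(n)$ from Theorem \ref{thm-uc}, set
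\begin{equation}\label{params}
h=|\log\e|^{-1/(6A+24)},\qquad s=h^{A+4},\qquad s_0=s^2=|\log\e|^{-1/3}.
\end{equation}
We call a quantity \emph{negligible} if its absolute value is at most $Ch^{-C}\exp(-h^{-4})$. A negligible quantity stays negligible when multiplied by a fixed power of $h^{-1}$.

We write $y\sim y'$, and call $y$ and $y'$ \emph{partners}, if $d(y,z_\alpha)\le\e$ and $d'(y',z'_\alpha)\le\e$ for some $\alpha$. Thus $p\sim p'$, and every point of either observed ball has a partner.

\begin{lemma}\label{lem-T}
There is a unitary map $\cT:L^2(M',\mu')\to L^2(M,\mu)$, preserving real functions, such that
$$\|\cT1-1\|+\|\cT k'^{\,y'}_t-k_t^y\|\le C\e^{1/(4n+2)}\qquad\text{for }y\sim y',\ t\in[1/2,1].$$
\end{lemma}

\begin{proof}
Put $\eta=\e^{1/(4n+2)}$. By the lower bound for the measure of balls, the set of triples $(y,y',t)$ in the statement has an $\eta$-net $(y_i,y_i',t_i)_{i=1}^N$ with $N\le C\eta^{-2n-1}=C\e^{-1/2}$. Let $f_0=1$ and $f_i=k_{t_i}^{y_i}$, and define $f_i'$ in the same way. The entries of the Gram matrix $\Gamma$ of the $f_i$ are $1$ and $H(y_i,y_j,t_i+t_j)$. By \eqref{heat-data} and \eqref{k-bounds}, they differ from those of $\Gamma'$ by at most $C\e$. So $\|\Gamma-\Gamma'\|\le C\e^{1/2}$. By operator monotonicity of the square root,
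$$\|\Gamma^{1/2}-\Gamma'^{1/2}\|\le\|\Gamma-\Gamma'\|^{1/2}\le C\e^{1/4}.$$
By polar decomposition there is a linear isometry $W:\R^{N+1}\to L^2(M)$ that maps the $i$-th column of $\Gamma^{1/2}$ to $f_i$. Define $W'$ likewise. Both $L^2$ spaces are separable and infinite-dimensional, so there is a real unitary $\cT$ with $\cT W'=W$. Then $\|\cT f_i'-f_i\|\le C\e^{1/4}$. The lemma follows, since $k_t^y$ and $k'^{\,y'}_t$ are $C$-Lipschitz in the point and in $t\in[1/2,1]$.
\end{proof}

The conclusion of Lemma \ref{lem-T} is unchanged if we exchange $M$ with $M'$ and $\cT$ with $\cT^*$. The same is therefore true of everything below.

\begin{lemma}\label{lem-wave}
For $y\sim y'$, $s_0\le\tau\le1$ and $|t|\le D+1$,
\begin{equation}\label{wave-data}
\big\|\cT\cos(t\sqrt{L'})k'^{\,y'}_\tau-\cos(t\sqrt L)k_\tau^y\big\|\le\exp(-s_0^{-3/2}).
\end{equation}
Moreover, if $y_1\sim y_1'$ and $y_2\sim y_2'$, then
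\begin{equation}\label{local-dist}
|d(y_1,y_2)-d'(y_1',y_2')|\le h.
\end{equation}
\end{lemma}

\begin{proof}
The function $\Phi(z)=\cT k'^{\,y'}_z-k_z^y$ is holomorphic for $\re z>0$. Its norm is at most $C\tau^{-n/2}$ for $\re z\ge\tau/4$, and at most $C\e^c$ on $[1/2,1]$. The Green potential
$$\int_{1/2}^1\log\Big|\frac{z+t'-\tau/2}{z-t'}\Big|\,dt'$$
is bounded by $C$ on $\{\re z\ge\tau/4\}$, vanishes on the boundary of this half-plane, and is at least $c\tau$ for $|z-\tau|\le\tau/2$. So the segment $[1/2,1]$ has harmonic measure at least $c\tau$ at the points of this disc. The two-constants theorem gives $\|\Phi(z)\|\le C\tau^{-n/2}\e^{c\tau}$ there.

The vector in \eqref{wave-data} equals $\sum_jt^{2j}\Phi^{(j)}(\tau)/(2j)!$. By Cauchy's estimates and $j!/(2j)!\le1/j!$, its norm is at most
$$C\tau^{-n/2}\e^{c\tau}e^{2t^2/\tau}\le\exp\big(-cs_0^{-2}+Cs_0^{-1}\big).$$
This proves \eqref{wave-data}.

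Taking $t=0$ and $\tau=s_0$, we see that $H(y_1,y_2,2s_0)$ and $H'(y_1',y_2',2s_0)$ differ by at most $Cs_0^{-n/2}\exp(-s_0^{-3/2})$. This is less than half of the lower bound in \eqref{gauss} for either kernel. Taking logarithms in \eqref{gauss} then gives $|d(y_1,y_2)^2-d'(y_1',y_2')^2|\le Cs_0|\log s_0|\le h^2$.
\end{proof}

Let $\rho=r_0/4$. We shall use Theorem \ref{thm-uc} in the following form.

\begin{lemma}\label{lem-uc}
Let $f\in L^2(M)$ be real with $\|f\|\le2$, and let $q\in M$ and $T\le D+1$. Suppose that
$$\big|\langle f,\cos(t\sqrt L)k_{s_0}^y\rangle\big|\le\exp(-h^{-2A-5})\qquad\text{for }d(y,q)<\rho,\ \ |t|+d(y,q)<T.$$
Then $e^{-s_1L}f(x)$ is negligible for $s\le s_1\le2s$ and $d(x,q)\le T-h$.
\end{lemma}

\begin{proof}
The inner product is a solution $w(t,y)$ of the wave equation, bounded by $Cs_0^{-n/2}$. We have $G_{s_1-s_0}w(0,x)=e^{-s_1L}f(x)$ and $h^{A+5}\le s_1-s_0\le h^A$. Apply Theorem \ref{thm-uc} to $w/(Cs_0^{-n/2})$, with $\exp(-h^{-2A-5})$ in place of $\e$ and $D+1$ in place of $D$. It gives $|e^{-s_1L}f(x)|\le Cs_0^{-n/2}\exp(-h^3/2s)$, which is negligible.
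\end{proof}

\begin{proposition}\label{prop-inter}
Put $\mathcal E_\tau=\cT e^{-\tau L'}-e^{-\tau L}\cT$.

{\rm(1)} For $0\le\tau\le1/2$, the norm of $e^{-sL}\mathcal E_\tau:L^2(M')\to L^\infty(M)$ is negligible.

{\rm(2)} For $2s\le\tau\le1/2$, the norm of $\mathcal E_\tau:L^2(M')\to L^2(M)$ is negligible.
\end{proposition}

\begin{proof}
Let $f'$ be real with $\|f'\|=1$, and put $f=\mathcal E_\tau f'$. For $y\in B(p,\rho)$ with partner $y'$ and $|t|\le D+1$,
$$\langle f,\cos(t\sqrt L)k_{s_0}^y\rangle=\langle\cT e^{-\tau L'}f',\cos(t\sqrt L)k_{s_0}^y\rangle-\langle\cT f',\cos(t\sqrt L)k_{s_0+\tau}^y\rangle.$$
By \eqref{wave-data}, both inner products on the right are within $\exp(-s_0^{-3/2})=\exp(-h^{-3A-12})$ of $\langle f',\cos(t\sqrt{L'})k'^{\,y'}_{s_0+\tau}\rangle$. Lemma \ref{lem-uc} with $q=p$ and $T=D+1$ proves (1).

Exchanging the manifolds and taking adjoints shows that $\mathcal E_\tau e^{-sL'}$ has negligible norm on $L^2$. Now (2) follows from the identity
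$$\mathcal E_\tau=\mathcal E_{\tau-s}\,e^{-sL'}+e^{-(\tau-2s)L}\,e^{-sL}\mathcal E_s.\qedhere$$
\end{proof}

\section{Reconstruction of metric and measure}\label{sec-recon}

Let $\cP$ be the set of pairs $q\sim q'$ with $d(q,p)\le2\rho$ and $d'(q',p')\le2\rho$. By \eqref{local-dist}, every point within distance $\rho$ of $p$ or of $p'$ occurs in such a pair. Define the closed relation
$$\cR=\big\{(x,x')\in M\times M':\ |d(x,q)-d'(x',q')|\le3h\ \text{ for all }(q,q')\in\cP\big\}.$$
It contains $(p,p')$, again by \eqref{local-dist}. By Lemma \ref{lem-top},
\begin{equation}\label{fibers}
\text{the fibers of $\cR$ over points of $M$ or of $M'$ have diameter at most }C\sqrt h.
\end{equation}
The operator $\cK=e^{-sL}\cT e^{-sL'}$ is a contraction. Its integral kernel is
$$\cK(x,x')=\langle\cT k'^{\,x'}_s,k_s^x\rangle,\qquad|\cK(x,x')|\le Cs^{-n}.$$

\begin{lemma}\label{lem-local}
The kernel $\cK(x,x')$ is negligible for $(x,x')\notin\cR$.
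\end{lemma}

\begin{proof}
By symmetry we may assume that $d(x,q)<d'(x',q')-3h$ for some $(q,q')\in\cP$. Proposition \ref{prop-inter}(1) with $\tau=s-s_0$ shows that $\cK(x,x')$ differs negligibly from $(e^{-(2s-s_0)L}\cT k'^{\,x'}_{s_0})(x)$. It is therefore enough to check the hypothesis of Lemma \ref{lem-uc} for
$$f=\cT k'^{\,x'}_{s_0}/\|k'^{\,x'}_{s_0}\|,\qquad T=d'(x',q')-2h.$$

Let $d(y,q)<\rho$ and $|t|+d(y,q)<T$. Then $y\in B(p,r_0)$, so it has a partner $y'$. By \eqref{local-dist},
$$d'(x',y')\ge d'(x',q')-d(y,q)-h>|t|+h.$$
By \eqref{gauss}, the part of $k'^{\,x'}_{s_0}$ outside $B(x',h/2)$ has norm at most $Cs_0^{-n}e^{-h^2/16s_0}$. The same holds for $y'$. The two remaining parts have supports more than $|t|$ apart. Finite speed of propagation on $M'$ thus gives
$$\big|\langle k'^{\,x'}_{s_0},\cos(t\sqrt{L'})k'^{\,y'}_{s_0}\rangle\big|\le Cs_0^{-2n}e^{-h^2/16s_0}.$$
Since $h^2/s_0=h^{-2A-6}$, this bound and \eqref{wave-data} give the hypothesis of Lemma \ref{lem-uc}.
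\end{proof}

\begin{proposition}\label{prop-corr}
The relation $\cR$ projects onto both $M$ and $M'$, and
\begin{equation}\label{distortion}
|d(x_1,x_2)-d'(x_1',x_2')|\le C\sqrt h\qquad\text{for }(x_1,x_1'),(x_2,x_2')\in\cR.
\end{equation}
If $E'\subset M'$ is closed and $E\subset M$ is the set of points related to a point of $E'$, then $\mu'(E')\le\mu(E)+h$. The same holds with the manifolds exchanged.
\end{proposition}

\begin{proof}
By Lemma \ref{lem-T},
\begin{equation}\label{mass}
\int_M\cK(x,x')\,d\mu(x)=\langle k'^{\,x'}_s,\cT^*1\rangle=1+\text{negligible}.
\end{equation}
In view of Lemma \ref{lem-local}, every $x'$ is related to some $x$. The converse follows by symmetry.

Let $t=h^2$. By Proposition \ref{prop-inter}(2), $\cT^*e^{-(t+2s)L}\cT-e^{-(t+2s)L'}$ has negligible norm. Apply this operator to $k'^{\,x_1'}_s$ and pair the result with $k'^{\,x_2'}_s$. We obtain
$$H'(x_1',x_2',t+4s)=\iint\cK(x,x_1')\,H(x,y,t)\,\cK(y,x_2')\,d\mu(x)\,d\mu(y)+\text{negligible}.$$
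By Lemma \ref{lem-local}, we may restrict the integral to $(x,x_1'),(y,x_2')\in\cR$. For such points, \eqref{fibers} gives $d(x,y)\ge d(x_1,x_2)-C\sqrt h$. Using \eqref{gauss} on both sides, we find
$$ch^{2n}\exp\Big(-\frac{d'(x_1',x_2')^2}{4h^2}\Big)\le Ch^{-C}\exp\Big(-\frac{(d(x_1,x_2)-C\sqrt h)_+^2}{4h^2}\Big)+\text{negligible}.$$
The left side is at least $ch^{2n}e^{-D^2/4h^2}$, so it absorbs the negligible term. Taking logarithms gives $d(x_1,x_2)\le d'(x_1',x_2')+C\sqrt h$. By symmetry, \eqref{distortion} follows.

Finally let $f=\cK1_{E'}$. Then $\|f\|\le\mu'(E')^{1/2}$, and $f$ is negligible outside $E$. By \eqref{mass}, $\int f\,d\mu$ differs negligibly from $\mu'(E')$. Hence, up to a negligible error,
$$\mu'(E')\le\int_Ef\,d\mu\le\mu(E)^{1/2}\mu'(E')^{1/2}\le\tfrac12\mu(E)+\tfrac12\mu'(E').$$
This gives the last assertion.
\end{proof}

We can now prove the two stability theorems.

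\begin{proof}[Proof of Theorem \ref{thm-heat}]
Since $d_{GHP}\le D+1$, we may assume that $\e$ is small. Suppose first that the spaces are smooth manifolds $M,M'\in\MM$. With $C$ as in \eqref{distortion}, extend the two metrics to $M\sqcup M'$ by
$$d(x,x')=\inf_{(y,y')\in\cR}\big(d(x,y)+C\sqrt h+d'(y',x')\big).$$
By \eqref{distortion} this is a metric, and related points are at distance at most $C\sqrt h$. Proposition \ref{prop-corr} and $(p,p')\in\cR$ give
$$d_{GHP}(M,M')\le C\sqrt h=C|\log\e|^{-1/(12A+48)}.$$

For general $X,X'$, choose manifolds $M_i\to X$ and $M_i'\to X'$ with approximations $\psi_i,\psi_i'$. For large $i$, the pairs $(\psi_i(z_\alpha),\psi_i'(z'_\alpha))$ form a $2\e$-sampling of the balls of radius $r_0/2$ about $\psi_i(p)$ and $\psi_i'(p')$. By \eqref{heat-conv}, they satisfy \eqref{heat-data} with $2\e$ in place of $\e$. Apply the smooth case and let $i\to\infty$.
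\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-spec}]
On both spaces $H(x,x,t)\le Ct^{-n}$ for $t\le1/2$. Integrating with $t=(2+\lambda_j)^{-1}$ gives $j+1\le C(2+\lambda_j)^n$. So for $t\in[1,2]$,
$$\Big|\sum_{j>J}e^{-\lambda_jt}\phi_j(x)\phi_j(y)\Big|\le e^{-\lambda_J/2}\sup_zH(z,z,1/2)\le C\exp(-cJ^{1/n}).$$
By \eqref{spec-data}, the sums over $j\le J$ at corresponding sample points differ by at most
$$C\e\,\sup_z\sum_je^{-\lambda_j}\big(1+\phi_j(z)^2\big)\le C\e.$$
Thus \eqref{heat-data} holds with error $C\e+C\exp(-cJ^{1/n})$. If this number is small, Theorem \ref{thm-heat} gives the estimate. Otherwise the estimate is trivial.

For the last assertion, choose any pointed space $X'\in\MMbar$ that produces the given data on a set containing $B(p',r_0)$. There is at least one, namely $X$. Let $\widehat X$ be a finite $J^{-1}$-net in $X'$ containing $p'$, and push $\mu'$ forward to it by a measurable nearest-point map. These choices refer only to the data. The estimate just proved, with $\e=0$, gives $d_{GHP}(X,\widehat X)\le CJ^{-c}+J^{-1}$.
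\end{proof}

\section{Optimality of the rates}

\begin{proof}[Proof of Theorem \ref{thm-sharp}(1)]
Let $a=1/(J+1)$, and consider the flat tori $\R/\Z\times\R/a\Z$ and $\R/\Z\times\R/\frac a2\Z$. On both, the first $J+1$ eigenpairs are those of the first factor. So \eqref{spec-data} holds with $\e=0$ under the diffeomorphism $(x,y)\mapsto(x,y/2)$. The diameters differ by at least $a^2/10$, so the Gromov-Hausdorff distance is at least $a^2/20$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-sharp}(2)]
We work on $\R/\Z\times\R/2\pi\Z$ with coordinates $(x,y)$ and $p=(0,0)$. Fix smooth functions $\chi_1(x),\chi_2(x)$ of integral one, supported in $(1/4,1/2)$ and $(1/2,3/4)$ respectively. For a large integer $k$ and $\theta\in\R$ put
$$g_\theta=(1+u_\theta)^2dx^2+dy^2,\qquad u_\theta=k^{-3}\big(\chi_1(x)\cos ky+\chi_2(x)\cos k(y+\theta)\big).$$
These metrics have area $2\pi$, are $O(1/k)$-close in $C^2$ to the flat metric, and equal it on the strip $V=\{|x|<1/4\}$. We compare $g_0$ and $g_{\pi/k}$.

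\smallskip
\emph{The heat kernels.} We use a complex deformation in the manner of Combes and Thomas \cite{CT}. Let $\psi(x)$ be smooth, supported in $(1/2,3/4)$, and equal to $1$ on $\supp\chi_2$. The change of variable $Y=y+\theta\psi(x)$ is the identity on $V$. It takes the measure of $g_\theta$ to the measure $\mu_0$ of $g_0$, and the Dirichlet form of $g_\theta$ to
$$a_\theta[f_1,f_2]=\int\Big(\frac{(\partial_x+\theta\psi'\partial_Y)f_1\cdot(\partial_x+\theta\psi'\partial_Y)\bar f_2}{(1+u_0)^2}+\partial_Yf_1\,\partial_Y\bar f_2\Big)d\mu_0.$$
This expression is a polynomial in $\theta$. There is $c>0$ independent of $k$ such that $|a_\theta[f,f]-a_0[f,f]|\le\frac12a_0[f,f]$ for complex $\theta$ with $|\theta|<2c$. The associated operators $L_\theta$ therefore form a holomorphic family of accretive sectorial operators. So $e^{-tL_\theta}$ is a contraction that depends holomorphically on $\theta$ \cite[Chapters VII and IX]{Ka}.

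For $f_1,f_2$ supported in $V$, the function $\Phi(\theta)=\langle e^{-tL_\theta}f_1,f_2\rangle$ is thus holomorphic and bounded by $\|f_1\|\|f_2\|$. For real $\theta$ it is the pairing of the heat kernel of $g_\theta$ with $f_1$ and $f_2$, so it has period $2\pi/k$. Hence it extends periodically to $|\im\theta|\le c$ with the same bound. Its $j$-th Fourier coefficient is at most $e^{-ck|j|}\|f_1\|\|f_2\|$, and so
$$|\Phi(\pi/k)-\Phi(0)|\le Ce^{-ck}\|f_1\|\|f_2\|\qquad\text{for all }t>0.$$
Take for $f_1,f_2$ the normalized indicator functions of discs of radius $e^{-ck/3}$, and use the Lipschitz bound in \eqref{k-bounds}. On $B(p,r_0)\times B(p,r_0)$ the two heat kernels then differ by at most $C\min\{t,1\}^{-3}e^{-ck/3}$. With $\e=e^{-ck/15}$ and $k$ large, this is at most $\e$ for all $t\ge\e$.

\smallskip
\emph{The distance.} For $g_0$, the loop $\{y=\pi/k\}$ is not contractible and has length $1-2k^{-3}$. For $g_{\pi/k}$, let $\Xi$ be a periodic primitive of $\chi_1-\chi_2$. The closed form
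$$dx+d\big(k^{-3}\Xi(x)\cos ky\big)=(1+u_{\pi/k})\,dx-k^{-2}\Xi(x)\sin ky\,dy$$
has norm at most $1+Ck^{-4}$. So a loop that winds in $x$ has length at least $1-Ck^{-4}$. A loop that winds in $y$ has length at least $2\pi$.

Suppose that there is a correspondence between the two surfaces with distortion $\eta\le1/1000$. Divide the loop $\{y=\pi/k\}$ of $g_0$ into $20$ arcs of equal length. Join points corresponding to the division points by minimizing geodesics of $g_{\pi/k}$. The resulting loop has length at most $1-2k^{-3}+20\eta$.

This loop is not contractible. Otherwise we could triangulate a contracting disc finely, carry the vertices back by the correspondence, and join them by minimizing geodesics of $g_0$. Every loop in a $g_0$-ball of radius $1/4$ is contractible. This applies to each triangle, and to each of the $20$ arcs together with the broken geodesic that replaces it. The original loop would then be contractible, which it is not.

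Hence $1-Ck^{-4}\le1-2k^{-3}+20\eta$, and $\eta\ge k^{-3}/20$ for large $k$. The Gromov-Hausdorff distance is therefore at least $k^{-3}/40\ge c|\log\e|^{-3}$.
\end{proof}

\end{document}
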